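\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\Is}{\mathrm{Is}}
\newcommand{\rsc}{\rho_{\mathrm{sc}}}

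\title{\bf Fluctuations of mixed $p$-spin models at the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the scaling limits of the free energy and the replica overlaps of mixed $p$-spin glasses, with spherical or Ising spins, in the critical window of a nondegenerate continuous phase transition. The overlaps are of order $N^{-1/3}$, and their limit is a cubic Gaussian multiplicative chaos over the Airy$_1$ point field. It depends on the mixture only through the $3$-spin coefficient. In zero field it agrees with the Sherrington--Kirkpatrick limit if and only if this coefficient vanishes. The proof is by comparison with the $2$-spin spherical model in a magnetic field.
\end{abstract}

\section{Introduction}

This paper concerns the mixed $p$-spin model at its critical temperature. The Hamiltonian is
\begin{equation}\label{eq:H}
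H_N(\sigma)=\frac12\sigma^TW\sigma+\sum_{p\ge3}\frac{\sqrt{\kappa_p}}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^N J_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p}.
\end{equation}
Here $W$ is a GOE matrix with off-diagonal variance $1/N$, the $J$'s are independent standard normal random variables, and the coefficients $\kappa_p\ge0$ decay exponentially. In terms of the overlap $R=\sigma\cdot\sigma'/N$, the covariance of $H_N$ is $N\xi(R)$, where
\[
\xi(q)=\frac{q^2}{2}+\zeta(q),\qquad \zeta(q)=\sum_{p\ge3}\kappa_pq^p .
\]
Let $\nu$ be the uniform probability measure on the sphere $\{|\sigma|^2=N\}$ (spherical spins) or on $\{\pm1\}^N$ (Ising spins). At inverse temperature $\beta$, in a Gaussian external field of strength $h$, the partition function is
\begin{equation}\label{eq:Z}
Z_N=\int\exp\Big(\beta H_N(\sigma)+h\sum_{i=1}^NJ_i\sigma_i\Big)\,\nu(\dd\sigma).
\end{equation}

\paragraph{The quadratic model at criticality.}
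When $\zeta=0$ this is the Sherrington--Kirkpatrick (SK) model or its spherical version (SSK) \cite{KTJ}. The critical point is $\beta=1$, $h=0$. For $\beta<1$ the free energy has Gaussian fluctuations of order one \cite{ALR,BL}. Baik and Lee \cite{BL} analyzed the SSK model through a contour integral. Landon \cite{Landon} and Johnstone, Klochkov, Onatski and Pavlyshyn \cite{JKOP} carried this analysis to the critical point, where the fluctuations are Gaussian with variance $\frac16\log N$.

For Ising spins, Talagrand \cite[Section 11.7]{Tal11} conjectured that the critical overlap is of order $N^{-1/3}$. Following bounds on the variance of the free energy in \cite{CL,DK,Sch}, Du and Huang \cite{DH1} proved this conjecture and the central limit theorem. They then identified the limiting overlap distribution in terms of the Airy$_1$ point field \cite{DH2}. Their method is a second moment computation, which shows that the ratio of the SK and SSK partition functions tends to one. It has been extended to a wider temperature window \cite{CLSX} and, as reported in \cite{DH1}, to perceptron models.

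\paragraph{Mixed models.}
For general $\xi$, limit theorems for the free energy are known at high temperature \cite{BB} and in a fixed external field \cite{CDP}. We know of no limit theorem at the critical point. The physics literature suggests that the SK answer should not always apply. The replica expansion at a continuous transition has two cubic terms, $w_1\operatorname{tr}Q^3$ and $w_2\sum Q_{ll'}^3$, and only the first is present in the SK model. Their ratio, which for \eqref{eq:H} is $w_2/w_1=3\kappa_3$, is predicted to govern the transition, and the transition becomes discontinuous when the ratio exceeds one \cite{GKS,Calt}.

We determine the critical behavior of every mixture with a nondegenerate continuous transition (Assumption \ref{ass}). For both kinds of spins we show the following.
\begin{enumerate}
\item The ratio of $Z_N$ to the SSK partition function, suitably normalized, converges to a positive random variable. The free energy is therefore asymptotically Gaussian with variance $\frac16\log N$.
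\item The quenched law of the overlaps, multiplied by $N^{1/3}$, converges along with all of its moments. The limit is the critical SSK measure reweighted by the exponential of a cubic Gaussian field.
\item The limit does not depend on the spins or on $\kappa_p$ for $p\ge4$, but it does depend on $\kappa_3$. In zero field it is the SK limit exactly when $\kappa_3=0$.
\end{enumerate}

\paragraph{The role of the magnetic field.}
A second moment computation does not suffice here. In the critical SSK model a small overlap $q$ has probability roughly $\e^{-Nq^3/6}$, and the cubic term multiplies this by $\e^{N\kappa_3q^3}$. The second moment of the ratio is thus exponentially large for $\kappa_3>1/6$, while the transition can remain continuous up to $\kappa_3=1/3$.

We instead fix one replica and consider the configurations having overlap at least $q$ with it. On this cap, we bound a fractional moment of the partition function by replacing all of the higher interactions with a magnetic field of strength about $\sqrt{\zeta'(q)}$. The constraint defining the cap acts as a second field. We are left with the SSK model in a magnetic field, to which we apply the contour integral method of Landon and Sosoe \cite{LS2}. The field moves the saddle a distance of order $q^2$ away from the spectrum. The resulting bound reaches the threshold $1/3$ and holds on every scale from $q\asymp N^{-1/3}$ to $q\asymp1$.

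We borrow several other ideas. The normalization by the SSK partition function and the two-replica comparison of the cube with the sphere are due to Du and Huang \cite{DH1,DH2}, and averaging the cube over rotations goes back to Comets \cite{Comets}. Our interpolation combines those of Kahane \cite{Kahane} and Guerra \cite{Guerra}, with an additional estimate for odd $p$. Guerra's bound was applied at a fixed macroscopic overlap in \cite{EK,HS}. The view of multiplicative chaos as a randomized shift is from Shamov \cite{Shamov}.

\subsection{Organization of paper}
Section \ref{sec:main} defines the limit and states the results. The random matrix inputs are in Section \ref{sec:rmt}, and the integral formulas are in Section \ref{sec:rep}. Section \ref{sec:tail} proves the main estimate, a tail bound for the overlap. We deduce the limit theorems in Section \ref{sec:conv}. Two auxiliary results on Ising spins are proven in the appendix.

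\section{Main results and notation}\label{sec:main}

\subsection{Notation}
We write $\kappa=\kappa_3$ and work in the critical window
\begin{equation}\label{eq:window}
\beta=1+bN^{-1/3},\qquad h^2=\theta N^{-2/3},
\end{equation}
where $b\in\R$ and $\theta\ge0$ are fixed. Brackets $\langle\cdot\rangle$ denote the average over independent replicas $\sigma^1,\sigma^2,\dots$ from the Gibbs measure of \eqref{eq:Z}, and $R_{ll'}=\sigma^l\cdot\sigma^{l'}/N$. The integral of $f$ against a measure $\mu$ is written $\mu(f)$.

The exponent in \eqref{eq:Z} is the sum of $\frac\beta2\sigma^TW\sigma$ and an independent Gaussian field with covariance $K(R)$, where
\[
K(q)=N\beta^2\zeta(q)+\theta N^{1/3}q .
\]
Let $Z_N^\circ$ be the average of $\exp(\frac\beta2\sigma^TW\sigma)$ over the sphere, and set
\[
X_N=\e^{-K(1)/2}\,Z_N/Z_N^\circ .
\]

For $g$ standard normal, let $\psi(\tau)=\E\log\cosh(\tau+\sqrt\tau g)-\tau/2$. We let $\Phi$ denote
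\[
\Phi_\sph(q)=\tfrac12\big(\xi(q)+q+\log(1-q)\big)\qquad\text{or}\qquad
\Phi_\Is(q)=\psi(\xi'(q))-\tfrac12\big(q\xi'(q)-\xi(q)\big),
\]
according to the type of spins. Both functions equal $\frac12(\kappa-\frac13)q^3+O(q^4)$ near $0$.

\begin{ass}\label{ass}
We have $\kappa<1/3$, and $\Phi(q)<0$ for all $0<q\le1$. Equivalently, $\Phi(q)\le-c_0q^3$ on $[0,1]$ for some $c_0>0$.
\end{ass}

This assumption is nearly necessary. By the optimality conditions for the Parisi formula \cite{Tal06,Chen}, the high temperature phase extends up to $\beta=1$ if and only if $\Phi\le0$ on $[0,1]$. Otherwise a discontinuous transition occurs at some $\beta<1$. So the assumption omits only the boundary cases, in which $\kappa=1/3$ or $\Phi$ has a second zero. The spherical $2+3$ model satisfies it for every $\kappa<1/3$.

\subsection{The limiting Gibbs measure}
Let $\chi_1>\chi_2>\cdots$ be the Airy$_1$ point field, and put
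\begin{equation}\label{eq:Xi}
v_i=\frac1{1+\chi_1-\chi_i},\qquad
\Xi=b+\lim_{m\to\infty}\Big(\Big(\frac{12m}{\pi^2}\Big)^{1/3}-\sum_{i\le m}v_i\Big).
\end{equation}
Given $\chi$, take independent $y_i\sim\mathcal N(0,v_i)$, and let $p_m$ be the density of $\sum_{i>m}(y_i^2-v_i)$. Let $\mu_\infty$ be the law of $(y_i)_{i\ge1}$ conditioned on $\sum_i(y_i^2-v_i)=\Xi$. This means that under $\mu_\infty$ the vector $(y_1,\dots,y_m)$ has density
\begin{equation}\label{eq:marg}
p_m\Big(\Xi-\sum_{i\le m}(y_i^2-v_i)\Big)\Big/p_0(\Xi)
\end{equation}
with respect to its Gaussian law. We check in Lemmas \ref{lem:G} and \ref{lem:ssk} that these definitions make sense. The measure $\mu_\infty$ describes the quadratic model; compare \cite{DH2}.

With new independent standard normal variables $g_i$ and $g_{ijk}$, define
\[
\cV_m(y)=\sqrt\theta\sum_{i\le m}g_iy_i+\sqrt\kappa\sum_{i,j,k\le m}g_{ijk}y_iy_jy_k,\qquad
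S_m(y,y')=\sum_{i\le m}y_iy_i' .
\]
The covariance of $\cV_m$ is $\cK(S_m)$, where $\cK(s)=\theta s+\kappa s^3$. Given $\chi$, the measures
\[
\cM_m(\dd y)=e_m(y)\,\mu_\infty(\dd y),\qquad e_m(y)=\exp\big(\cV_m(y)-\tfrac12\cK(S_m(y,y))\big),
\]
form a nonnegative martingale with mean $\mu_\infty$. Almost surely they converge weakly to a measure $\cM$ on $\R^{\mathbb N}$, whose total mass we call $\cZ$.

\begin{prop}\label{prop:limit}
Let $\kappa<1/3$. Then $\E[\cZ\mid\chi]=1$ and $\cZ>0$ almost surely. If $y,y'$ are independent samples from $\cG=\cM/\cZ$, then $S_m(y,y')$ converges in probability to a finite limit $S(y,y')$.
\end{prop}

We write $\langle\cdot\rangle_\cG$ for the average over independent samples $y^1,y^2,\dots$ from $\cG$, and $S_{ll'}=S(y^l,y^{l'})$.

\subsection{Fluctuations in the critical window}
The next two theorems hold for spherical and for Ising spins, under Assumption \ref{ass} and \eqref{eq:window}. All results of this section are proven in Section \ref{sec:proofs}.

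\paragraph{Free energy.}
\begin{thm}[Free energy fluctuations]\label{thm:fe}
The random variable $X_N$ converges in distribution to $\cZ$. Moreover,
\[
\frac{\log Z_N-\frac12N\beta^2\xi(1)-\frac12\theta N^{1/3}+\frac1{12}\log N}{\sqrt{\frac16\log N}}
\]
converges in distribution to a standard normal random variable.
\end{thm}

\paragraph{Overlap between replicas.}
\begin{thm}[Quenched overlap fluctuations]\label{thm:over}
Let $k\ge2$, and let $F$ be a continuous function of at most polynomial growth. Then
\[
\Big\langle F\big((N^{1/3}R_{ll'})_{l<l'\le k}\big)\Big\rangle\longrightarrow
\Big\langle F\big((S_{ll'})_{l<l'\le k}\big)\Big\rangle_\cG
\]
in distribution, jointly with $X_N\to\cZ$ and jointly over any finite number of such $F$. In particular, $N^{2/3}\langle R_{12}^2\rangle$ converges in distribution, and its limit is almost surely positive and finite.
\end{thm}

\paragraph{Dependence on the cubic term.}
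The limits above involve only $b$, $\theta$ and $\kappa$. The first part of our last result is a rigorous form of the replica weight $w_2\sum Q_{ll'}^3$.

\begin{thm}[Universality classes]\label{thm:class}
Let $\kappa<1/3$.
\begin{enumerate}
\item[(1)] For every $k\ge2$ and every measurable function $F\ge0$ of $(S_{ll'})_{l<l'\le k}$,
\begin{equation}\label{eq:replica}
\E\big[\cZ^k\langle F\rangle_\cG\mid\chi\big]=\int F\,\exp\Big(\sum_{l<l'}\big(\theta S_{ll'}+\kappa S_{ll'}^3\big)\Big)\,\dd\mu_\infty^{\otimes k}.
\end{equation}
Distinct pairs $(\theta,\kappa)$ give distinct joint laws of $\cZ$ and the quenched distribution of $S_{12}$.
\item[(2)] Let $\theta=0$. If $\kappa=0$, then $\cZ=1$, $\cG=\mu_\infty$, and the quenched distribution of $S_{12}$ is symmetric. If $\kappa>0$, then $\langle S_{12}\rangle_\cG>0$ almost surely.
\end{enumerate}
\end{thm}

Our limits are in distribution with respect to the disorder. We do not prove convergence of disorder averages such as $N^{2/3}\E\langle R_{12}^2\rangle$.

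\section{Results from random matrix theory}\label{sec:rmt}

Write $W=O\Lambda O^T$. Here $\Lambda$ is diagonal with entries $\lambda_1>\dots>\lambda_N$, and $O$ is an independent Haar orthogonal matrix. Let $\rsc$ be the semicircle density, and define $\gamma_i$ by $\int_{\gamma_i}^2\rsc=i/N$. Set
\[
\chi_i^N=N^{2/3}(\lambda_i-2),\qquad d_i=\chi_1^N-\chi_i^N,\qquad v_i^N=\frac1{1+d_i},\qquad \bar d_i=N^{2/3}(2-\gamma_i)\asymp i^{2/3}.
\]
In the following theorem, (1) can be found in \cite{RRV} and (2) in \cite{EYY}. Part (3) is from \cite[Section 6]{LS1}; see also \cite[Section 6.2 and Appendix C.3]{LS2}. Part (4) is from \cite{Landon}; see also \cite{JKOP}.

\begin{thm}\label{thm:rmt}
\begin{enumerate}
\item[(1)] For each $m$, the vector $(\chi_i^N)_{i\le m}$ converges in distribution to $(\chi_i)_{i\le m}$.
\item[(2)] Let $\eps>0$. With probability tending to one, $|\chi_i^N+\bar d_i|\le N^\eps\min(i,N+1-i)^{-1/3}$ for all $i$.
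\item[(3)] There are $c,C>0$ with the following property. For each $\eps>0$ there is an $i_0$ such that, for large $N$,
\begin{gather*}
\PP\big[\chi_i^N\le-ci^{2/3}\text{ for all }i\ge i_0\big]\ge1-\eps,\\
\E\big[|\chi_i^N+\bar d_i|\,\one\{\chi_i^N\le-ci^{2/3}\}\big]\le Ci^{-1/3}(\log i)^2\qquad(i_0\le i\le N^{2/5}).
\end{gather*}
\item[(4)] Under \eqref{eq:window}, $(\log Z_N^\circ-\frac14N\beta^2+\frac1{12}\log N)/\sqrt{\frac16\log N}$ converges in distribution to a standard normal random variable.
\end{enumerate}
\end{thm}

By (1)--(3) and Markov's inequality, the random variables
\[
T_N=\|W\|+\max_i\,i^{2/3}v_i^N+\sum_i i^{-1}|\chi_i^N+\bar d_i|
\]
are tight. For Ising spins we also need the following lemma, which is proven in Appendix \ref{app}.

\begin{lem}\label{lem:far}
Consider Ising spins under Assumption \ref{ass}. For all $q_0>0$ and $k\ge1$, in probability,
\begin{equation}\label{eq:far}
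N^k\,\E\big[X_N\langle\one\{|R_{12}|>q_0\}\rangle\mid\Lambda\big]\longrightarrow0 .
\end{equation}
\end{lem}

\subsection{Reduction to deterministic spectra}\label{sec:reg}
\begin{defn}
A deterministic sequence of spectra is \emph{regular} if $\sup_NT_N<\infty$ and each $\chi_i^N$ has a limit $\chi_i$. For Ising spins we also require \eqref{eq:far} for all $q_0$ and $k$.
\end{defn}

By Skorokhod's theorem, every subsequence has a further subsequence along which the GOE spectra can be coupled so that they are almost surely regular, with $\chi$ the Airy$_1$ field. It therefore suffices to prove our convergence statements conditionally on a regular sequence. \emph{From here until the appendix we fix a regular sequence.} The symbols $\PP$ and $\E$ refer to the remaining randomness. Constants may depend on the sequence and on $\xi$, $b$ and $\theta$, and $N$ is always large.

Define $n=\beta N^{1/3}=N^{1/3}+b$ and
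\[
G(z)=(z-1)n-\sum_{i=1}^N\log\frac{z+d_i}{1+d_i},\qquad
\Phi_0(q)=\frac12\Big(\frac{q^2}2+q+\log(1-q)\Big).
\]

\begin{lem}\label{lem:G}
Uniformly over $q\in(0,1)$ such that $w=N^{2/3}q^2/(1-q)\ge1$,
\[
G'(w)=nq+O(1),\qquad G(w)=2N\Phi_0(q)+nqw+O(w),\qquad \sum_i(w+d_i)^{-2}\le Cw^{-1/2}.
\]
Furthermore, the limit \eqref{eq:Xi} exists, and $G'(1)\to\Xi$.
\end{lem}

\begin{proof}
We have $w+d_i\ge c(w+i^{2/3})$, which gives the third estimate. It also gives
\[
\sum_i\Big|\frac1{w+d_i}-\frac1{w+\bar d_i}\Big|\le C\sum_ii^{-4/3}\big(1+|\chi_i^N+\bar d_i|\big)\le C .
\]
The point $x=2+N^{-2/3}w$ equals $(1-q)+(1-q)^{-1}$, so $\int(x-E)^{-1}\rsc(E)\,\dd E=1-q$. Comparing a monotone sum with its integral, we get $\sum_i(w+\bar d_i)^{-1}=N^{1/3}(1-q)+O(1/w)$. This proves the estimate for $G'(w)=n-\sum_i(w+d_i)^{-1}$. The estimate for $G$ follows by integration, since $G(1)=0$ and
\[
\int_0^qu\,\dd\Big(\frac{u^2}{1-u}\Big)=\frac{q^3}{1-q}+2\Phi_0(q).
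\]
In the same way, $\sum_{i>m}|v_i^N-1/\bar d_i|\le Cm^{-1/3}$. Since $\int(2-E)^{-1}\rsc(E)\,\dd E=1$, we find
\[
G'(1)=b+N^{1/3}\int_{\gamma_m}^2\frac{\rsc(E)}{2-E}\,\dd E-\sum_{i\le m}v_i^N+O(m^{-1/3}).
\]
For fixed $m$, the second term on the right tends to $(12m/\pi^2)^{1/3}$. Let $N\to\infty$ and then $m\to\infty$.
\end{proof}

\section{Representation formulas}\label{sec:rep}

We use the coordinates $y=\beta^{1/2}N^{-1/3}O^T\sigma$. Then $|y|^2=n$, and we put
\[
S=y\cdot y'=nR .
\]
Let $\omega$ be the uniform probability measure on $\{|y|^2=n\}$. The SSK Gibbs measure becomes $\mu=\rho\,\omega$, where $\rho(y)$ is proportional to $\exp(-\frac12\sum_id_iy_i^2)$. Let $\nu_O$ be the image of $\nu$. For spherical spins $\nu_O=\omega$, and for Ising spins $\E\nu_O=\omega$.

By rotation invariance, the rest of the exponent in \eqref{eq:Z} is a Gaussian field $V(y)$ which has covariance $K(R)$ and is independent of $O$. Since
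\begin{equation}\label{eq:K}
K(s/n)=\beta^{-1}\cK(s)+O(N^{-1/3}s^4),
\end{equation}
with the error coming from the terms $p\ge4$, we may take the linear and cubic part of $V$ to be $\beta^{-1/2}\cV_N$. This couples the models for different $N$. Define
\[
D(y)=\rho(y)\,\e^{V(y)-K(1)/2},\qquad M=D\,\nu_O,\qquad M^\sph=D\,\omega .
\]
The total mass of $M$ is $X_N$, the Gibbs measure is $M/X_N$, and $\E M=\mu$.

\subsection{The spherical model in a magnetic field}
The measure $\mu$ is the law of independent $y_i\sim\mathcal N(0,v_i^N)$ conditioned on $|y|^2=n$, that is, on $\sum_i(y_i^2-v_i^N)=G'(1)$. Let $p_m^N$ be the density of $\sum_{i>m}(y_i^2-v_i^N)$ before conditioning. Put
\[
Y(y)=\max_{j\le N}\Big|\sum_{i\le j}(y_i^2-v_i^N)\Big| .
\]

\begin{lem}\label{lem:ssk}
\begin{enumerate}
\item[(1)] Each $p_m$ is continuous and positive, and $p_m^N\to p_m$ uniformly. The law of $(y_i)_{i\le m}$ under $\mu$ converges in total variation to its law under $\mu_\infty$.
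\item[(2)] For each $k$, the quantities $\mu(Y^k)$, $\mu^{\otimes2}(|S|^k)$ and $\mu^{\otimes2}(|y^T\Lambda y'|^k)$ are bounded in $N$. Also $\mu^{\otimes2}(|S-S_m|^2)\le Cm^{-1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $v_i^N\to v_i$ and $v_i^N\le Ci^{-2/3}$, so the characteristic function of $p_m^N$ converges pointwise. Its modulus at $t$ is at most $(1+4t^2(v_{m+4}^N)^2)^{-1}$. Fourier inversion gives continuity and uniform convergence.

By \eqref{eq:Xi}, $\sum_iv_i=\infty$. For each $j$, with positive probability both $\sum_{i\le j}y_i^2\le1$ and $\sum_{i>j}(y_i^2-v_i)\le0$. Hence the support of $p_{m+1}$ is unbounded below. Convolving with the density of $y_{m+1}^2-v_{m+1}$ shows that $p_m>0$ everywhere. The marginals of $\mu$ are given by \eqref{eq:marg} with $p^N$, $v^N$ and $G'(1)$ in place of $p$, $v$ and $\Xi$. This proves (1).

The same argument shows that under $\mu$ each of the two vectors $(y_i)_{i\le4}$ and $(y_i)_{i>4}$ has density at most $C$ with respect to its Gaussian law. Split each sum in (2) into these two blocks. It then suffices to prove (2) for independent Gaussians. There it follows from $\sum_{i>m}(v_i^N)^2\le Cm^{-1/3}$, the equivalence of moments of Gaussian polynomials, and Doob's inequality.
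\end{proof}

By (2) and Fatou's lemma, $S_m$ converges in $L^2(\mu_\infty^{\otimes2})$. This defines the overlaps on the right side of \eqref{eq:replica}. It also follows that the overlap array under $\mu^{\otimes k}$ converges in law to the one under $\mu_\infty^{\otimes k}$.

The next identity is \cite[Proposition 4.1]{LS2} in our scaling.

\begin{prop}\label{prop:contour}
For $u\in\R^N$ and $w\ge1$,
\[
\int\e^{u\cdot y}\mu(\dd y)=\frac1{4\pi\ii\,p_0^N(G'(1))}\int_{w-\ii\infty}^{w+\ii\infty}\exp\Big(\frac12G(z)+\frac12\sum_i\frac{u_i^2}{z+d_i}\Big)\dd z .
\]
Consequently,
\begin{equation}\label{eq:field}
\int\e^{u\cdot y}\mu(\dd y)\le Cw\exp\Big(\frac12G(w)+\frac12\sum_i\frac{u_i^2}{w+d_i}\Big).
\end{equation}
\end{prop}

\begin{proof}
Before conditioning, the expectation of $\exp(u\cdot y-\frac12(z-1)|y|^2)$ is
\[
\prod_i\Big(\frac{1+d_i}{z+d_i}\Big)^{1/2}\exp\Big(\frac{u_i^2}{2(z+d_i)}\Big).
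\]
Laplace inversion at $|y|^2=n$ gives the identity. For $z=w+\ii t$ we have $\operatorname{Re}(z+d_i)^{-1}\le(w+d_i)^{-1}$. Keeping four factors of the product, we also have $|\e^{(G(z)-G(w))/2}|\le(1+t^2/(w+d_4)^2)^{-1}$. Finally, $p_0^N(G'(1))\to p_0(\Xi)>0$.
\end{proof}

\subsection{Two replicas on the cube}
Let $\hat R$ be the point of $\{-1+2j/N:0\le j\le N\}$ nearest to $R=R(y,y')$. When $|\hat R|\le1/2$, rotate $y'$ in the plane of $y$ and $y'$ until the overlap equals $\hat R$. This gives the point
\begin{equation}\label{eq:round}
\hat y'=\hat Ry+\Big(\frac{1-\hat R^2}{1-R^2}\Big)^{1/2}(y'-Ry)=(1+\eps_1)y'+\eps_2y,
\end{equation}
where $|\eps_1|\le C(|R|+N^{-1})/N$ and $|\eps_2|\le C/N$. Since $\log\rho(y)=\frac12N^{2/3}y^T\Lambda y+\text{const}$,
\begin{equation}\label{eq:rho}
|\log\rho(\hat y')-\log\rho(y')|\le C\big(|R|+N^{-1}+N^{-1/3}|y^T\Lambda y'|\big)\le C' .
\end{equation}
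Define $\mu^{(2)}=\E(\rho\,\nu_O)^{\otimes2}$, so that $\E M^{\otimes2}=\e^{K(R)}\mu^{(2)}$.

\begin{lem}\label{lem:cube}
\begin{enumerate}
\item[(1)] Consider Ising spins. If $F\ge0$ vanishes for $|R|>1/2$, then
\[
\E\,\nu_O^{\otimes2}(F)=\iint_{|\hat R|\le1/2}F(y,\hat y')\,\varpi(\hat R)\,\omega(\dd y)\,\omega(\dd y'),
\]
where $\varpi$ is a function satisfying $|\log\varpi(q)|\le C(Nq^4+|q|+N^{-1})$.
\item[(2)] Consider either type of spins. Let $F$ be a bounded continuous function of $((y_i)_{i\le m},(y'_i)_{i\le m},S)$ which vanishes for large $|S|$. Then $\mu^{(2)}(F)-\mu^{\otimes2}(F)\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varpi(q)$ be the ratio of $2^{-N}\binom N{N(1+q)/2}$ to $\omega^{\otimes2}(\hat R=q)$. The two sides of (1) then define rotation invariant measures on pairs with the same distribution of the overlap, so they agree. Under $\omega^{\otimes2}$ the density of $R$ is $(1+O(N^{-1}))\sqrt{N/2\pi}\,(1-R^2)^{(N-3)/2}$. By this and Stirling's formula, the numerator and denominator of $\varpi(q)$ are both of the form
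\[
\sqrt{2/(\pi N)}\,\exp\big(-Nq^2/2+O(Nq^4+|q|+N^{-1})\big).
\]
This proves (1).

Part (2) is trivial for spherical spins. For Ising spins, $\mu^{(2)}(F)$ is the $\mu^{\otimes2}$-integral of $F(y,\hat y')\varpi(\hat R)\rho(\hat y')/\rho(y')$. This function is bounded uniformly in $N$. By \eqref{eq:round}, \eqref{eq:rho} and Lemma \ref{lem:ssk}, its difference from $F(y,y')$ tends to $0$ in $\mu^{\otimes2}$-probability.
\end{proof}

\subsection{The rooted measure}
Define a probability measure for the disorder and a point $y$, called the root, by $\E^*f=\E\int f\,M(\dd y)$. The law of $(V,y)$ under $\PP^*$ is the same for both types of spins. By the Cameron--Martin formula, $y$ has law $\mu$ and
\begin{equation}\label{eq:shift}
V=\tilde V+K(R(y,\cdot)),
\end{equation}
where $\tilde V$ is independent of $y$ and has the original law of $V$.

Let $A$ be a set of pairs, with sections $A_y=\{y':(y,y')\in A\}$. Since $\PP^*[X_N\le\delta]\le\delta$, we have for every $\delta>0$ that
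\begin{equation}\label{eq:root}
\E\big[X_N\langle\one_A\rangle\big]=\E^*\big[M(A_y)/X_N\big]\le2\delta+\PP^*\big[M(A_y)>\delta^2\big].
\end{equation}

\section{Tail estimates for the overlap}\label{sec:tail}

This section is devoted to the following bound.

\begin{prop}\label{prop:tail}
Under Assumption \ref{ass}, for every $k$ there is a $C_k$ such that for all $t\ge1$,
\[
\E\big[X_N\langle\one\{|S|>t\}\rangle\big]\le C_kt^{-k}.
\]
\end{prop}

Since $|S|\le n$, we may assume throughout that $t_0\le t\le n$, where $t_0$ is a large constant.

\subsection{Comparison with a magnetic field}
In the next lemma, $\pi$ is any probability measure on the sphere. The function $L(q)=\sum_{p\ge1}L_pq^p$ is any power series with nonnegative coefficients and radius of convergence greater than one. For a Gaussian field $U$ with covariance $L(R)$, we write $\pi_L=\e^{U-L(1)/2}\pi$. If $L$ is linear, then $U$ is a Gaussian magnetic field.

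\begin{lem}\label{lem:compare}
Let $0<q\le1$ and $0<\alpha<1$, and let $\ell(x)=L'(q)x$. For every measurable set $B$,
\[
\e^{\alpha L(q)/2}\,\E\,\pi_L(B)^\alpha\le\e^{\alpha qL'(q)/2}\,\E\,\pi_\ell(B)^\alpha+\pi(B)^{\alpha(1-\alpha)}\,\big\|L(|R|)\big\|_{2/\alpha^2},
\]
where the norm is taken with respect to $\pi^{\otimes2}$.
\end{lem}

\begin{proof}
We may assume that $\pi(B)>0$. Put $r=qL'(q)-L(q)\ge0$ and $\Delta=(\ell-L-r)_+$. We first check that
\[
x^p\ge q^p+pq^{p-1}(x-q)\qquad\text{for all }p\ge1\text{ and }x\ge-q .
\]
For $x\ge0$ this is convexity, and for $p=1$ it is an identity. For $-q\le x<0$ and $p\ge2$, the left side is at least $-q^p$ and the right side is at most $-q^p$. Hence $\Delta(x)=0$ for $x\ge-q$. Also $\Delta(x)\le L(|x|)$, because $\ell(x)-r\le0$ for $x<0$.

For $0\le\tau\le1$, let $L_\tau=\tau(L+r)+(1-\tau)\ell$. The constant term is realized by one independent Gaussian variable. Let $P_\tau$ be the restriction of $\pi_{L_\tau}$ to $B$, and let $f(\tau)=\E P_\tau(B)^\alpha$. Then
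\[
f(0)=\E\,\pi_\ell(B)^\alpha,\qquad f(1)=\e^{-\alpha(1-\alpha)r/2}\,\E\,\pi_L(B)^\alpha .
\]
Gaussian integration by parts gives
\[
f'(\tau)=\frac{\alpha(1-\alpha)}2\,\E\big[P_\tau(B)^{\alpha-2}P_\tau^{\otimes2}\big(\ell(R)-L(R)-r\big)\big]
\le\E\big[P_\tau(B)^{\alpha-2}P_\tau^{\otimes2}(\Delta(R))\big].
\]
Apply Jensen's inequality, first to the probability measure $P_\tau^{\otimes2}/P_\tau(B)^2$ and then to $\E$. The powers of $P_\tau(B)$ cancel, and we obtain
\[
f'(\tau)\le\Big(\E P_\tau^{\otimes2}\big(\Delta(R)^{2/\alpha}\big)\Big)^{\alpha/2}
=\Big(\iint_{B\times B}\Delta(R)^{2/\alpha}\e^{L_\tau(R)}\,\dd\pi^{\otimes2}\Big)^{\alpha/2}.
\]
Wherever $\Delta(R)>0$, we have $L_\tau(R)\le\ell(R)\le-qL'(q)$. H\"older's inequality with exponents $1/(1-\alpha)$ and $1/\alpha$ now gives
\[
f'(\tau)\le\e^{-\alpha qL'(q)/2}\,\pi(B)^{\alpha(1-\alpha)}\,\|L(|R|)\|_{2/\alpha^2}.
\]
Integrate over $\tau$ and use $\E\,\pi_L(B)^\alpha\le\e^{\alpha r/2}f(1)$.
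\end{proof}

\subsection{Spherical spins}
\begin{prop}\label{prop:sph}
Suppose that $\Phi_\sph(q)\le-c_0q^3$ on $[0,1]$. There is a $c_1>0$ such that for every $k$ and $t\ge1$,
\[
\PP^*\Big[\int_{|S(y,y')|>t}\e^{c_1|S(y,y')|^3}M^\sph(\dd y')>1\Big]\le C_kt^{-k}.
\]
\end{prop}

\begin{proof}
We will choose small constants $\eta$ and $c_1$, then a small $\alpha$, and finally $t_0$. In this proof $C$ may depend on $\eta$, but not on $\alpha$. By Lemma \ref{lem:ssk}(2), the root satisfies $Y(y)\le\sqrt t$ with probability at least $1-C_kt^{-k}$. Fix such a root.

\emph{Step 1: one cap.} Let $q\le(1+\eta)^{-1}$ be such that $s=nq\ge t/2$, and define
\[
B=\{y':y\cdot y'\ge s\},\qquad w=\frac{N^{2/3}q^2}{1-q},\qquad a=\frac{K'(q)}n .
\]
Then $w\asymp s^2$, $a\le Cs^2$ and $as=qK'(q)$. The sequence $(w+d_i)^{-1}$ is decreasing. Summation by parts and Lemma \ref{lem:G} give
\begin{equation}\label{eq:resolvent}
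w^2\sum_i\frac{y_i^2}{w+d_i}\le w^2\sum_i\frac{v_i^N}{w+d_i}+wY(y)
=w^2\,\frac{G'(w)-G'(1)}{w-1}+wY(y)\le ws+Cs^{5/2}.
\end{equation}
Note that $\one_B(y')\le\e^{w(y\cdot y'-s)}$. Using \eqref{eq:field} with $u=wy$, and then Lemma \ref{lem:G}, we get
\begin{equation}\label{eq:cap0}
\log\mu(B)\le-ws+\tfrac12G(w)+\tfrac12ws+Cs^{5/2}\le N\Phi_0(q)+Cs^{5/2}.
\end{equation}

Now let $\ell(x)=K'(q)x$. The field with covariance $\ell(R)$ is $\sqrt a\,\tilde g\cdot y'$, where $\tilde g$ is a standard Gaussian vector. Using \eqref{eq:field} with $u=wy+\sqrt a\,\tilde g$, we get
\[
\mu_\ell(B)\le Cw\exp\Big(-ws-\frac{an}2+\frac12G(w)+\frac12\sum_i\frac{(wy_i+\sqrt a\,\tilde g_i)^2}{w+d_i}\Big).
\]
For small $\alpha$ we have $\alpha a\le w/2$. An explicit Gaussian integration then gives
\begin{align*}
\frac1\alpha\log\E\exp\Big(\frac\alpha2\sum_i\frac{(wy_i+\sqrt a\,\tilde g_i)^2}{w+d_i}\Big)
&=-\frac1{2\alpha}\sum_i\log\Big(1-\frac{\alpha a}{w+d_i}\Big)+\frac12\sum_i\frac{w^2y_i^2}{w+d_i-\alpha a}\\
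&\le\frac a2\big(n-G'(w)\big)+\frac{ws}2+C\alpha s^3+Cs^{5/2}.
\end{align*}
Here we used \eqref{eq:resolvent}, the inequality $-\log(1-x)\le x+x^2$ on $[0,\frac12]$, and $a^2\sum_i(w+d_i)^{-2}\le Cs^3$. Since $aG'(w)=qK'(q)+O(s^2)$, it follows that
\begin{equation}\label{eq:cap1}
\frac1\alpha\log\E\,\mu_\ell(B)^\alpha\le N\Phi_0(q)-\tfrac12qK'(q)+C\alpha s^3+Cs^{5/2}.
\end{equation}

Insert \eqref{eq:cap0} and \eqref{eq:cap1} into Lemma \ref{lem:compare}, with $\pi=\mu$ and $L=K$. The norm there is at most $C_\alpha$, by Lemma \ref{lem:ssk}(2) and the bound $K(|R|)\le C(|S|+|S|^3)$. Also $N|\Phi_0(q)|\le Cs^3$. Therefore
\[
\E\,\mu_K(B)^\alpha\le C_\alpha\exp\Big(\alpha\big[N\Phi_0(q)-\tfrac12K(q)+C\alpha s^3+Cs^{5/2}\big]\Big).
\]
Finally, $N\Phi_0(q)+\frac12K(q)=N\Phi_\sph(q)+O(s^2)\le-c_0s^3+O(s^2)$. We conclude that
\begin{equation}\label{eq:cap}
\E\big(\e^{K(q)}\mu_K(B)\big)^\alpha\le C_\alpha\exp\Big(\alpha\big[-c_0s^3+C\alpha s^3+Cs^{5/2}\big]\Big).
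\end{equation}
The same bound holds for the opposite cap $-B$, because $Y(-y)=Y(y)$.

\emph{Step 2: summation over scales.} Let $q_j=(1+\eta)^{-j}$ and $s_j=nq_j$, and let $B_j$ be the corresponding cap. The set $\{|S|>t\}$ is covered by the shells $\{q_j\le|R|\le q_{j-1}\}$ with $j\ge1$ and $s_j\ge t/2$. On the $j$th shell,
\[
c_1|S|^3+K(R)\le K(q_j)+(8c_1+C_0\eta)s_j^3,
\]
where $C_0$ does not depend on $\eta$. By \eqref{eq:shift}, the conditional law of $M^\sph$ given the root is that of $\e^{K(R(y,\cdot))}\mu_K$.

Let $I$ be the integral in the statement. We apply \eqref{eq:cap} to the caps $\pm B_j$ and use the subadditivity of $x\mapsto x^\alpha$. This gives
\[
\E^*[I^\alpha\mid y]\le2C_\alpha\sum_{j\ge1:\,s_j\ge t/2}\exp\Big(\alpha\big[(-c_0+8c_1+C_0\eta+C\alpha)s_j^3+Cs_j^{5/2}\big]\Big).
\]
Choose the constants in the order stated, so that each square bracket is at most $-c_0s_j^3/2$. The right side is then at most $C'\e^{-c't^3}$, and Markov's inequality completes the proof.
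\end{proof}

For spherical spins, Proposition \ref{prop:tail} follows from this result and \eqref{eq:root}, with $\delta=\e^{-c_1t^3/2}$.

\subsection{Ising spins}
By Lemma \ref{lem:psi} in the appendix, $\Phi_\sph\le\Phi_\Is$. So Proposition \ref{prop:sph} applies. We also use the standard gradient bound for mixed $p$-spin Hamiltonians \cite[Appendix C]{BSZ}: with probability at least $1-\e^{-cN}$,
\begin{equation}\label{eq:lip}
|V(x)-V(x')|\le CN|x-x'|/\sqrt n\qquad\text{for all }x,x'\text{ on the sphere.}
\end{equation}
The shift in \eqref{eq:shift} satisfies such a bound deterministically. Hence \eqref{eq:lip} also holds with $\PP^*$-probability at least $1-\e^{-cN}$, for a larger $C$.

Let $\cE$ be the event that \eqref{eq:lip} holds and that $\int_{|S|>t-1}\e^{c_1|S|^3}\dd M^\sph\le1$. It depends only on $(V,y)$. Since $t\le n$, we have $\PP^*[\cE^c]\le C_kt^{-k}$. On $\cE$, the bounds \eqref{eq:round}, \eqref{eq:rho} and \eqref{eq:lip} imply that $D(\hat y')\le CD(y')$.

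Fix $q_0>0$ so small that $\varpi(\hat R)\le C\e^{c_1|S|^3/2}$ whenever $|\hat R|\le q_0$. Let $A=\{|S|>t,\ |R|\le q_0\}$. We apply Lemma \ref{lem:cube}(1) conditionally on $V$, and find
\begin{align*}
\E^*\big[\one_\cE M(A_y)\big]&=\E\iint\one_\cE\,\one_A(y,\hat y')\,D(y)D(\hat y')\,\varpi(\hat R)\,\omega(\dd y)\,\omega(\dd y')\\
&\le C\,\E^*\Big[\one_\cE\int_{|S|>t-1}\e^{c_1|S|^3/2}\,\dd M^\sph\Big]\le C\e^{-c_1(t-1)^3/2}.
\end{align*}
By Markov's inequality and \eqref{eq:root} with $\delta=\e^{-c_1t^3/16}$, we get $\E[X_N\langle\one_A\rangle]\le C_kt^{-k}$. The pairs with $|R|>q_0$ contribute at most $C_kN^{-k}$, by \eqref{eq:far}. This completes the proof of Proposition \ref{prop:tail}. \qed

\section{Convergence of the Gibbs measure}\label{sec:conv}

\subsection{Approximation by finitely many modes}
We now show that, to leading order, $M$ depends on the disorder only through finitely many coefficients of $V$.

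\begin{prop}\label{prop:approx}
Suppose that Assumption \ref{ass} holds. Let $f$ be a bounded continuous function of finitely many coordinates. Then
\begin{align}
\lim_{m\to\infty}\limsup_{N\to\infty}\ \E\big[X_N\langle|S-S_m|\wedge1\rangle\big]&=0,\label{eq:approxS}\\
\lim_{m\to\infty}\limsup_{N\to\infty}\ \E\big|M(f)-\cM_m(f)\big|&=0.\label{eq:approxM}
\end{align}
\end{prop}

\begin{proof}
Fix $0<\delta<1$. By Proposition \ref{prop:tail}, there is a $t$ such that $\E[X_N\langle\one\{|S|>t\}\rangle]\le\delta$. Choose $0<\eps\le\delta$ so that $|\cK(s)-\cK(s')|\le\delta/2$ whenever $|s|\le t+1$ and $|s-s'|\le2\eps$.

Given $m$ and $r$, let $\phi$ be a continuous function of $((y_i)_{i\le m},(y_i')_{i\le m},S)$ with values in $[0,1]$. We take it equal to one on the set
\[
|S|\le t,\qquad|S-S_m|\le\eps,\qquad\max_{i\le m}(|y_i|+|y_i'|)\le r,
\]
and supported in the same set with $t+1$, $2\eps$ and $r+1$ in place of $t$, $\eps$ and $r$.

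If $0\le F\le1$, then $X_N\langle F\rangle\le M^{\otimes2}(F)^{1/2}$. Apply this to $F=(1-\phi)\one\{|S|\le t\}$. By \eqref{eq:K} and Lemma \ref{lem:cube}(2), applied to a continuous majorant of $F$,
\begin{equation}\label{eq:phi}
\limsup_N\E\big[X_N\langle1-\phi\rangle\big]\le\delta+\Big(\e^{\cK(t)}\limsup_N\mu^{\otimes2}(1-\phi)\Big)^{1/2}\le2\delta .
\end{equation}
By Lemma \ref{lem:ssk}, the last inequality holds for every large $m$, once $r$ is large depending on $m$. Since $|S-S_m|\wedge1\le2\eps+(1-\phi)$, this proves \eqref{eq:approxS}.

For \eqref{eq:approxM}, we may assume by linearity that $1\le f\le2$. We take $m$ large enough that $f$ depends only on the first $m$ coordinates. Let $\cF_m$ be generated by the coefficients of $\cV_m$, and define
\[
U=M(f),\qquad\bar U=\E[U\mid\cF_m],\qquad Q=M^{\otimes2}(\phi\cdot f\otimes f)\le U^2 .
\]
We have $\bar U=\mu(fe_{m,N})$, where $e_{m,N}(y)=\exp(\beta^{-1/2}\cV_m(y)-\cK(S_m(y,y))/(2\beta))$. For fixed values of the coefficients, $e_{m,N}$ is bounded uniformly in $y$ and $N$, and it tends to $e_m$ locally uniformly. So $\bar U\to\cM_m(f)>0$ pointwise. By Scheff\'e's lemma, the convergence also holds in $L^1$. Next,
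\[
\E[Q\mid\cF_m]=\mu^{(2)}\Big(\phi\cdot(fe_{m,N})^{\otimes2}\,\e^{K(R)-\cK(S_m)/\beta}\Big).
\]
On the support of $\phi$, the last exponent is at most $\delta/2+o(1)$. Lemma \ref{lem:cube}(2) therefore gives $\limsup_N\E[Q\mid\cF_m]\le\e^{\delta/2}\cM_m(f)^2$ pointwise. It follows that the $\cF_m$-measurable event
\[
\cE=\big\{\E[Q\mid\cF_m]\le(1+\delta)\bar U^2\big\}
\]
has probability tending to one. Hence $\E[\one_{\cE^c}|U-\bar U|]\le2\E[\one_{\cE^c}\bar U]\to0$.

On $\cE$ we compare both $U$ and $\bar U$ with $\sqrt Q$. By \eqref{eq:phi}, for large $N$,
\[
\E\big[U-\sqrt Q\big]\le\E\frac{U^2-Q}U\le4\,\E\big[X_N\langle1-\phi\rangle\big]\le9\delta .
\]
Expanding the square and using $\E[\one_\cE\bar U]=\E[\one_\cE U]$, we get
\[
\E\Big[\one_\cE\frac{(\sqrt Q-\bar U)^2}{\bar U}\Big]\le\delta\,\E\bar U+2\,\E\big[\one_\cE(U-\sqrt Q)\big]\le20\delta .
\]
By the Cauchy--Schwarz inequality, $\E[\one_\cE|U-\bar U|]\le9\delta+\sqrt{40\delta}$. Since $\delta$ is arbitrary, \eqref{eq:approxM} follows.
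\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:limit} and Theorem \ref{thm:fe}]
For each $\kappa<1/3$ there is a model satisfying Assumption \ref{ass}, namely the spherical model with $\zeta(q)=\kappa q^3$. By \eqref{eq:approxM}, the sequence $\cM_m(f)$ is Cauchy in $L^1$. It therefore converges to $\cM(f)$ in $L^1$. Using \eqref{eq:approxM} again, we find for every model satisfying the assumption that
\begin{equation}\label{eq:L1}
M(f)\longrightarrow\cM(f)\quad\text{in }L^1 .
\end{equation}
Taking $f=1$ gives $X_N\to\cZ$ in $L^1$ and $\E\cZ=1$.

Fix $j$. The measures $\cM_m/e_j$, $m\ge j$, also form a martingale with mean $\mu_\infty$, and they are independent of $\cF_j$. Let $\cM^{[j]}$ be their weak limit. Since $e_j$ is bounded, continuous and positive,
\begin{equation}\label{eq:factor}
\cM=e_j\,\cM^{[j]} .
\end{equation}
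Thus $\{\cZ=0\}$ is independent of every $\cF_j$, and its probability is $0$ or $1$. As $\E\cZ=1$, it is $0$.

By \eqref{eq:L1}, each finite dimensional marginal of the Gibbs measure converges weakly, in probability, to the corresponding marginal of $\cG$. Together with \eqref{eq:approxS} and Fatou's lemma, this shows that
\[
\E\big[\cZ\langle|S_m-S_{m'}|\wedge1\rangle_\cG\big]\to0\qquad\text{as }m,m'\to\infty .
\]
Since $\cZ>0$, the sequence $S_m$ converges in probability. This proves the proposition.

By the reduction in Section \ref{sec:reg}, $X_N\to\cZ$ in distribution for the original model. In particular $\log X_N$ is tight. The central limit theorem now follows from Theorem \ref{thm:rmt}(4) and the identity $\log Z_N=\log Z_N^\circ+\frac12K(1)+\log X_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:over}]
Recall that $N^{1/3}R=S/\beta$ and $\beta\to1$. Suppose first that $F$ is bounded and Lipschitz. If each overlap $S$ is replaced by $S_m$, then $\langle F\rangle\to\langle F\rangle_\cG$ in probability, by the convergence of the marginals. The error from this replacement vanishes in probability as $N\to\infty$ and then $m\to\infty$. This follows from \eqref{eq:approxS}, Proposition \ref{prop:limit}, and the fact that $X_N\to\cZ>0$.

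Proposition \ref{prop:tail} gives $\E[X_N\langle|S|^j\rangle]\le C_j$ for every $j$, so each $\langle|S|^j\rangle$ is tight. A truncation then extends the convergence to continuous $F$ of polynomial growth. All of these limits hold in probability in our coupling, which gives joint convergence in distribution.

Finally,
\begin{equation}\label{eq:psd}
\langle S^2\rangle=\sum_{i,j}\langle y_iy_j\rangle^2\ge\langle y_1^2\rangle^2,\qquad\langle S\rangle=\sum_i\langle y_i\rangle^2\ge\langle y_1\rangle^2 .
\end{equation}
By Fatou's lemma, the first inequality gives $\langle S^2\rangle_\cG\ge\langle y_1^2\rangle_\cG^2$. The right side is positive because $\E\cM=\mu_\infty$ does not charge $\{y_1=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
We use the spherical model with $\zeta(q)=\kappa q^3$. Let $\mathbb Q_k$ be the law of $V+\sum_{l\le k}K(R(y^l,\cdot))$, where the $y^l$ are independent samples from $\mu$. The density of $\mathbb Q_1$ with respect to $\mathbb Q_0$ is $X_N$, which is uniformly integrable. So $\mathbb Q_1$ is contiguous to $\mathbb Q_0$ as $N\to\infty$. The same Markov kernel maps $\mathbb Q_k$ to $\mathbb Q_{k+1}$ for every $k$, and Markov kernels preserve contiguity. By induction, every $\mathbb Q_k$ is contiguous to $\mathbb Q_0$. In particular, $X_N$ is tight under $\mathbb Q_k$.

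Let $F\ge0$ be continuous with compact support. By the Cameron--Martin formula,
\[
\E\big[X_N^k\langle F\rangle\big]=\mu^{\otimes k}\Big(F\,\e^{\sum_{l<l'}K(R_{ll'})}\Big),\qquad
\E\big[X_N^k\langle F\rangle\one\{X_N>x\}\big]\le C_F\,\mathbb Q_k[X_N>x].
\]
The inequality shows that $X_N^k\langle F\rangle$ is uniformly integrable. We may therefore pass to the limit in the identity, using \eqref{eq:K}. This gives \eqref{eq:replica} for such $F$, and hence for all measurable $F\ge0$.

Taking $k=2$, we see that the measure $\E[\cZ^2\langle\one\{S_{12}\in\dd s\}\rangle_\cG]$ is $\e^{\theta s+\kappa s^3}$ times the law of $S$ under $\mu_\infty^{\otimes2}$. This law is symmetric. Its support is unbounded, since $y_1y_1'$ is unbounded and $\mu_\infty$ is invariant under $y_1\mapsto-y_1$. The same is true after averaging over $\chi$. The density of the measure with respect to its reflection is then $\e^{2\theta s+2\kappa s^3}$, which determines $\theta$ and $\kappa$. This proves (1).

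The claims in (2) for $\kappa=0$ follow from the definitions. Let $\kappa>0$. By \eqref{eq:psd}, $\langle y_1^2\rangle$ is tight, so $\langle y_1\rangle\to\langle y_1\rangle_\cG$ in probability. Hence $\langle S\rangle_\cG\ge\langle y_1\rangle_\cG^2$. By \eqref{eq:factor},
\[
\cZ\langle y_1\rangle_\cG=\int y_1\exp\big(\sqrt\kappa\,g_{111}y_1^3-\tfrac12\kappa y_1^6\big)\,\cM^{[1]}(\dd y).
\]
The measure $\cM^{[1]}$ is nonzero, is independent of $g_{111}$, and does not charge $\{y_1=0\}$. The right side is therefore strictly increasing in $g_{111}$, and so it is almost surely nonzero.
\end{proof}

\appendix
\section{Proofs of auxiliary results for Ising spins}\label{app}

\begin{lem}\label{lem:psi}
For $\tau\ge0$ we have $\psi(\tau)\ge\frac12(\tau-\log(1+\tau))$ and $\psi(\tau)\ge\log\cosh(\tau/2)$. Moreover, $\Phi_\Is\ge\Phi_\sph$.
\end{lem}

\begin{proof}
The quantity $\tau/2-\psi(\tau)$ is the mutual information between a uniform sign $\epsilon$ and $\sqrt\tau\epsilon+g$. It is at most $\frac12\log(1+\tau)$, the capacity of the Gaussian channel. This is the first inequality. Since $\min_{\tau\ge0}\{(1-q)\tau-\log(1+\tau)\}=q+\log(1-q)$, it implies that $\Phi_\Is\ge\Phi_\sph$.

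The same mutual information equals $\E I(T)$, where
\[
T=\tanh(\tau+\sqrt\tau g),\qquad I(x)=\sum_{j\ge1}\frac{x^{2j}}{2j(2j-1)} .
\]
The coefficient of $x^{2j}$ in $-\log(1-x^2/2)-I(x)$ is nonnegative for $j\le3$ and negative for $j\ge4$. These coefficients sum to zero. Hence $I(x)\le\log2-\log(2-x^2)$ on $[-1,1]$.

A Gaussian change of variables gives $\E\sqrt{1-T^2}=\e^{-\tau/2}$. The function $x\mapsto\log(1+x^2)$ is convex on $[0,1]$. By Jensen's inequality, $\tau/2-\psi(\tau)\le\log2-\log(1+\e^{-\tau})$, which is the second inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:far}]
In this proof we average over all of the disorder, including $W$. The exponent in \eqref{eq:Z} has covariance $L(R)$, where $L(q)=N\beta^2\xi(q)+\theta N^{1/3}q$. In the notation of Lemma \ref{lem:compare}, the measure $\nu_L$ has total mass $\tilde X=Z_N/\E Z_N$.

Fix $\sigma\in\{\pm1\}^N$ and $q\in[q_0,1]$. Let $B=\{\sigma':R(\sigma,\sigma')=q\}$, $\tau=L'(q)/N$ and $\ell(x)=N\tau x$. By Chernoff's bound and Lemma \ref{lem:psi},
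\[
\nu(B)\le\e^{-Nq\tau/2}\cosh^N(\tau/2)\le\e^{N(\psi(\tau)-q\tau/2)} .
\]
Since $\one_B\le\e^{N\tau(R-q)}$, we also have
\[
\nu_\ell(B)\le\e^{-Nq\tau-N\tau/2}\prod_{i=1}^N\cosh(\tau+\sqrt\tau\,\tilde g_i),
\]
where the $\tilde g_i$ are independent standard normal variables. Gaussian concentration then gives
\[
\E\,\nu_\ell(B)^\alpha\le\exp\big(\alpha N[\psi(\tau)-q\tau+C\alpha]\big).
\]
By Lemma \ref{lem:compare}, uniformly in $q\in[q_0,1]$,
\[
\E\big(\e^{L(q)}\nu_L(B)\big)^\alpha\le CN\exp\big(\alpha N[\Phi_\Is(q)+C\alpha+o(1)]\big)\le\e^{-cN},
\]
provided that $\alpha$ is small. The same bound holds for $-B$, and $L(-q)\le L(q)$.

Under the rooted measure associated with $\nu_L$, the field is shifted by $L(R(\sigma,\cdot))$, as in \eqref{eq:shift}. The overlap takes at most $N+1$ values. Summing over them, we see that the $\alpha$th rooted moment of $\nu_L(|R(\sigma,\cdot)|>q_0)$ is exponentially small. The inequality \eqref{eq:root} holds for $\nu_L$ with the same proof. Taking $\delta=\e^{-c'N}$ with $c'$ small, we obtain
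\[
\E\big[\tilde X\langle\one\{|R_{12}|>q_0\}\rangle\big]\le3\e^{-c'N}.
\]
Finally, $X_N=\tilde X\,\e^{N\beta^2/4}/Z_N^\circ$. The factor $\e^{N\beta^2/4}/Z_N^\circ$ depends only on $\Lambda$, and it is $\e^{o(N)}$ in probability by Theorem \ref{thm:rmt}(4). Markov's inequality gives \eqref{eq:far}.
\end{proof}

\end{document}
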